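\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{lem}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{probl}{Problem}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GU}{\operatorname{GU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\iw}{\operatorname{iw}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\title{\hfill{\normalsize MSC2020: 20D06, 20E45, 20G40, 20G41}\\[1cm]
\bf Products of three involutions\\ in finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

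\begin{document}
\sloppy
\maketitle

\begin{abstract}
We find all nonabelian finite simple groups in which every element is a product
of at most three involutions. The exceptions are linear and unitary groups
described by explicit arithmetic conditions. Together with the classification of
strongly real simple groups and Malcolm's upper bound, this gives the involution
width of every nonabelian finite simple group.
\end{abstract}

\section*{Introduction}

The {\em involution width} $\iw(G)$ of a group $G$ is the least $k$ such that each
element of $G$ is a product of at most $k$ involutions. This article answers the
following question.

\begin{probl}
Determine $\iw(G)$ for every nonabelian finite simple group $G$.
\end{probl}

We count the identity among the involutions. An element is {\em strongly real} if
it is a product of two involutions, and {\em $3$-reflectional} if it is a product
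of three. Thus $g$ is $3$-reflectional exactly when $tg$ is strongly real for some
involution $t$.

The groups of width $2$ are the subject of Problem 14.82 from the Kourovka
notebook. Their classification was completed by Vdovin and Gal't \cite{VG}, who
settled the last case ${}^3D_4(q)$. Malcolm \cite{M} proved that $\iw(G)\le4$ for
every nonabelian finite simple group, and that $\iw(G)\le3$ for alternating and
sporadic groups. He also deduced $\iw(G)\le 3$ for the orthogonal groups of
dimension at least $7$ in odd characteristic from \cite[Theorem 8.5]{KT}.
Kn\"uppel and Nielsen \cite{KN} found the width of $\SL_n(q)$. Their result shows
that the value $4$ occurs, and it decides the case of $\PSL_n(q)$ with
$(n,q-1)=1$. For the symplectic groups $\Sp_n(q)$ themselves see \cite{dSP2}.
To our knowledge, the choice between $3$ and $4$ was not known in general for the
remaining simple groups. We write $\PSL_n^+=\PSL_n$ and $\PSL_n^-=\PSU_n$.

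\begin{theorem} {\em (Main Theorem)}
A nonabelian finite simple group contains an element that is not a product of at
most three involutions if and only if it is isomorphic to one of the following:
\begin{itemize}
\item[{\rm (1)}] $\PSL_n^\eps(q)$, where $n\ge6$ is even and $q-\eps$ does not divide $2n$;
\item[{\rm (2)}] $\PSL_n^\eps(q)$, where $n\ge5$ is odd and $q-\eps$ does not divide $4n$;
\item[{\rm (3)}] $\PSU_n(q)$, where $n\ge5$ and $q$ are both odd;
\item[{\rm (4)}] $\PSU_3(q)$, where $q\not\equiv2\pmod3$.
\end{itemize}
\end{theorem}

\noindent Combining this with \cite{VG,M}, we solve Problem 1.

\begin{theorem}
Let $G$ be a nonabelian finite simple group. Then $\iw(G)=2$ if $G$ is one of the
strongly real groups listed in {\rm\cite[Theorem 3]{VG}}, $\iw(G)=4$ if $G$ is
listed in Theorem~$1$, and $\iw(G)=3$ in all other cases. In particular, every
simple group of exceptional Lie type other than ${}^3D_4(q)$ has width $3$.
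\end{theorem}

We take a parabolic subgroup that $g$ moves to an opposite one and move it back by
an involution $t$. Then $tg$ lies in this subgroup, and the freedom in $t$ controls
the eigenvalues of $tg$. The starting point is the theorem of Leeb and
Abramenko--Brown \cite{AB} on opposition in buildings; compare \cite{EG,PVM}.
We also use a triangularization in the spirit of Sourour \cite{So}, Levelt's
rigidity theorem \cite{BH}, and the companion matrix technique of Ballantine
\cite{Ba} and de Seguins Pazzis \cite{dSP}. The obstruction in (1) and (2) is a
projective form of the one in \cite{Ba,KN}. The obstruction in (3) is related to
\cite{GSV}.

\section{Preliminary results}

Throughout, $q$ is a power of a prime $p$, and $Z$ is the group of scalars in
$\GL_n^\eps(q)$, cyclic of order $q-\eps$. A matrix represents an element of
$\PSL_n^\eps(q)$ exactly when its determinant lies in $Z^n$. A Jordan block is
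denoted by $J_m(\lambda)$. A {\em pseudo-reflection} is a matrix $\rho$ with
$\rk(\rho-1)=1$. For odd $q$, a {\em skew involution} is a matrix with square $-1$
and eigenvalues $\pm\sqrt{-1}$ of equal multiplicity, so its determinant is $1$.

We use Wall's description of conjugacy classes \cite{Wa}. In particular, similar
elements of $\GU_n(q)$ are conjugate. Real elements of $\GL_n(q)$ are strongly
real. The full orthogonal groups are strongly real, and so is $\Sp_n(q)$ for even
$q$. For odd $q$, each element of $\Sp_n(q)$ is inverted by an antisymplectic
involution. For these facts see \cite{Wo,Gow}.

\begin{lem}\label{real}
Let $y\in\GL_n^\eps(q)$ be real and have no eigenvalue $\pm1$. Then $y$ is strongly
real. For odd $q$ it is also a product of two skew involutions, which can be chosen
in $\Sp_n(q)$ if $y\in\Sp_n(q)$.
\end{lem}

\begin{proof}
By \cite{Wa}, $y$ is conjugate into both $\operatorname{O}_n^\pm(q)$ and
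$\Sp_n(q)$. Let $q$ be odd and let $s$ be an antisymplectic involution inverting
$y$. Since $y-y^{-1}$ is invertible, $\F_q[y]$ is \'etale of rank $2$ over
$\F_q[y+y^{-1}]$. So it contains $c$ with $c^sc=-1$, and $sc$ is a symplectic skew
involution inverting $y$.
\end{proof}

\begin{lem}\label{det}
Let $q$ be odd and let $t,s\in\GL_n^\eps(q)$ be involutions. If the two eigenspaces
of $t$ have different dimensions, then some involution of determinant $-1$ commutes
with $t$ and $s$. Consequently, if $4\mid n$, an element of $\SL_n^\eps(q)$ that is
$3$-reflectional in $\GL_n^\eps(q)$ is $3$-reflectional in $\SL_n^\eps(q)$.
\end{lem}

\begin{proof}
The operator $ts-st$ anticommutes with $t$, so it has a nilpotent Jordan block of
odd size. Such a block can be generated by an eigenvector of $t$ lying in a primary
component of $ts$, and can be chosen nondegenerate if $\eps=-$. It is then a direct
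summand for $\langle t,s\rangle$. Take $-1$ on it and $1$ on an invariant
(orthogonal) complement. For the last claim, make the two factors of determinant
$-1$ adjacent by conjugation, and multiply both by this involution.
\end{proof}

\begin{lem}\label{glue}
Let $g\in\GL_n(q)$ be a direct sum of cyclic matrices with characteristic
polynomials $f_1,\dots,f_m$, where $\deg f_j\ge2$ for $j\ge2$. Let $h_j$ be monic,
with $\deg h_j=\deg f_j$ and $h_j(0)=-f_j(0)$. Then there is an involution $t$, with
$\rk(t-1)=m$ for odd $q$, such that $gt$ is cyclic with characteristic polynomial
$\prod h_j$. If $\det g=\pm1$, then $g$ is $3$-reflectional in $\GL_n(q)$.
\end{lem}

\begin{proof}
Use companion matrices. Let $t$ fix all basis vectors except the last vector $e$ of
each summand. Let it send $e$ to $-e+w$ plus the first vector of the next summand,
if there is one. Here $w$ is a combination of the earlier vectors of the same
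summand, chosen so that the $j$th diagonal block of $gt$ is the companion matrix of
$h_j$. Then $t^2=1$, and the first basis vector is cyclic for $gt$.

For the last claim take $h_j=(X-x_j)(X-x_j')(X-1)^{\deg f_j-2}$ with $x_1=1$ and
$x_{j+1}=1/x_j'$. If $\deg f_1=1$, take $h_1=X-x_1'$. Then $x_m'=\det(gt)=\pm1$, so
$gt$ is real.
\end{proof}

Let $g$ be an isometry of a unitary or symplectic space $V$. A totally isotropic
subspace $W$ is {\em admissible} if the form $b(w,w')=(gw,w')$ is nondegenerate on
$W$. For example, an isotropic complement to an eigenspace $\ker(g-\lambda)$, where
$\lambda\bar\lambda=1$, is admissible. The same holds in orthogonal spaces.

If $W$ is admissible, then $H=W\oplus gW$ is nondegenerate. The map $g$ followed by
the projection to $H^\perp$ is an isometry $g'$ of $H^\perp$, called the
{\em reduction} of $g$. Let $t=t_H\oplus t'$ be an isometry such that $t_H$
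interchanges $W$ and $gW$ and $t_H^2=\pm1$. Then $tg$ stabilizes $W$, acts on
$W^\perp/W$ as $t'g'$, and acts on $W$ by a matrix $Sb$. By varying $t_H$ we obtain
\begin{itemize}
\item every invertible hermitian $S$, if $V$ is unitary and $t_H^2=1$;
\item every invertible skew-hermitian $S$, if $V$ is unitary and $t_H^2=-1$;
\item every invertible symmetric $S$, if $V$ is symplectic and $t_H^2=-1$.
\end{itemize}
Successive reductions amount to one reduction with block triangular $b$. In the
unitary case, with $k=\dim W$,
\begin{equation}\label{mult}
\det g'/\det g=(-1)^k\,\ov{\det b}\,/\det b .
\end{equation}
If $k=1$, we call this ratio the {\em multiplier} of the line $W$.

A polynomial is {\em unitary} if it is the characteristic polynomial of a unitary
matrix. Its {\em determinant} is the product of its roots.

\begin{lem}\label{lev}
Let $g\in\GU_m(q)$ be cyclic with characteristic polynomial $f$, and let $h$ be a
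unitary polynomial coprime to $f$.
\begin{itemize}
\item[{\rm(1)}] If $\deg h=m$ and $\det h=-\det f$, then $tg$ is cyclic with
polynomial $h$ for some involution $t$.
\item[{\rm(2)}] If $\deg h=m-2$, then the reduction of $g$ along some admissible
line is cyclic with polynomial $h$.
\item[{\rm(3)}] Let $m=2$, and let $x\ne x'$ be elements of $Z$ with
$xx'=-\det g$. Then $tg$ is similar to $\diag(x,x')$ for some involution $t$,
unless $g$ is similar to $J_2(x)$ or $J_2(x')$.
\end{itemize}
\end{lem}

\begin{proof}
Let $f_1$ be unitary of degree $m$ and coprime to $f$. The companion matrices of
$f$ and $f_1$ form an absolutely irreducible pair whose quotient is a
pseudo-reflection. By Levelt's theorem, such a pair is determined up to conjugacy
by $f$ and $f_1$; the proof in \cite[\S3]{BH} works over any field. Comparing the
pair with its conjugate dual gives an invariant hermitian form. Hence $\rho g$ is
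cyclic with polynomial $f_1$ for some unitary pseudo-reflection $\rho$.

Taking $f_1=h$ gives $\det\rho=-1$ and proves (1). In (3), use (1) if neither $x$
nor $x'$ is an eigenvalue of $g$, and a diagonal $t$ otherwise.

For (2), use Hilbert's Theorem 90 to find $\gamma\ne0$ such that $f_1=f+\gamma Xh$
is unitary. Then $\rho$ is a transvection with an isotropic center
$\langle v\rangle$, and $f(X)\,((X-g)^{-1}gv,v)$ is proportional to $Xh$. In
particular $(gv,v)\ne0$. Up to a constant, the same expression is the determinant
of $X-g:v^\perp\to V/\langle gv\rangle$, which is $X\det(X-g')$. Finally, $g'$ is
cyclic, because an eigenvector for a root $\mu$ of $h$ must be proportional to
$(\mu-g)^{-1}gv$ modulo $v$.
\end{proof}

\begin{lem}\label{bil}
Let $b\in\GL_m(q)$, and let $S$ run over the invertible symmetric matrices.
\begin{itemize}
\item[{\rm(1)}] The form $b$ is congruent to a block triangular matrix whose
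diagonal blocks have size $1$ or are alternating of size $2$. For $m\ge2$, it is
also congruent to one with blocks of size $2$ and at most one block of size $3$.
\item[{\rm(2)}] Let $m=2$. If $b$ is alternating, the characteristic polynomial of
$Sb$ can be any $X^2-D$ with $D\ne0$. Otherwise it can be any split polynomial
without root $0$, and any $X^2-\tau X+D$ with $\tau D\ne0$.
\item[{\rm(3)}] Let $m=3$. The characteristic polynomial of $Sb$ can be made
irreducible. It can also be made to have an irreducible quadratic factor.
\end{itemize}
\end{lem}

\begin{proof}
For (1), split off vectors with $b(w,w)\ne0$ as long as possible, and then
alternating planes. In particular, every nondegenerate form of dimension at least
$2$ has a nondegenerate plane, which gives the second claim.

In (2), the alternating and split cases are immediate. Let
$b=\left(\begin{smallmatrix}c&0\\ \beta&d\end{smallmatrix}\right)$ and
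$S=\left(\begin{smallmatrix}s&u\\ u&\kappa\end{smallmatrix}\right)$. Eliminating
$s$ leaves the equation $cu^2+\beta u\kappa+d\kappa^2-\tau\kappa+D/d=0$. It is
solvable if its quadratic part is nondegenerate. Otherwise that part is a multiple
of the square of a linear form independent of $\kappa$, and the equation is
solvable because $\tau\ne0$.

For (3), take $w\ne0$ with $b(w,w)=0$. If the plane $b(\cdot,w)=0$ contains $x$
with $b(x,x)\ne0$, then the plane $b(x,\cdot)=0$ is nondegenerate and contains $w$.
Otherwise the first plane is alternating and nondegenerate. So we may take
$$b=\begin{pmatrix}c&0&0\\ \beta_1&0&e\\ \beta_2&e'&d\end{pmatrix},\qquad
S=\begin{pmatrix}s&0&1\\ 0&\kappa&0\\ 1&0&0\end{pmatrix}.$$
The polynomial of $Sb$ is $X^3-(sc+\beta_2)X^2-(\kappa e'\beta_1+cd)X-\kappa cee'$.
Fix $\kappa\ne0$. Each nonzero element of $\F_q$ is a root for exactly one $s$, so
some $s$ gives no root.

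An irreducible quadratic factor is provided by (2), unless $q$ is even and the
lower $2\times2$ block is alternating. In that case $d=0$, and we can arrange
$\beta_1=0$. We then obtain every $X^3+\alpha X^2+D$ with $D\ne0$, including
$(X^2+\tau X+\nu)(X+\nu/\tau)$ with irreducible first factor.
\end{proof}

Let $\K$ be $\F_{q^2}$ or $\F_q\times\F_q$ with its nontrivial involution. Write
$\K=\F_q\oplus\F_q\vartheta$, where $\vartheta+\bar\vartheta$ is $0$ for odd $q$ and
$1$ for even $q$. We call $b\in\GL_k(\K)$ {\em quasihermitian} if it is a
$\K$-multiple of a hermitian matrix.

\begin{lem}\label{herm}
Suppose that $b\in\GL_k(\K)$ is not quasihermitian.
\begin{itemize}
\item[{\rm(1)}] If $\K$ is a field, then $b(w,w)\in\F_q^*$ for some $w$, unless
$k=2$ and, in a suitable basis,
$b=\left(\begin{smallmatrix}0&\beta\\ \bar\beta&\gamma\end{smallmatrix}\right)$.
\item[{\rm(2)}] Let $k=2$, let $\det b$ and $D$ lie in $\F_q^*$, and let
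$\tau\in\K$. Suppose that either $\K$ is a field and $\tau^2\notin\F_q$, or
$\tau\in\F_q^*$ and $b-b^*$ is invertible. Then $Sb$ has characteristic polynomial
$X^2-\tau X+D$ for some hermitian $S$.
\end{itemize}
\end{lem}

\begin{proof}
Write $b=b'+\vartheta b''$ with linearly independent hermitian $b'$ and $b''$.
In (1), suppose that $b'$ vanishes at all zeros of $b''$. If $\rk b''\ge2$, this
forces $b'\in\F_qb''$. So $\rk b''=1$ and $b$ vanishes on a hyperplane, which gives
the stated exception.

In (2), $\det$ is a nondegenerate quadratic form on the $4$-dimensional space of
hermitian matrices. Let $\langle\ ,\ \rangle$ be its polar form, and replace $S$ by
its adjugate. The trace condition reads
$\langle S,b'\rangle+\vartheta\langle S,b''\rangle=\tau$. It defines an affine plane
parallel to $\{b',b''\}^\perp$. If the span of $b'$ and $b''$ is nondegenerate,
then $\det$ takes all values on this plane.

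The condition $\det b\in\F_q$ means that $\langle b',b''\rangle$ equals $0$ for odd
$q$ and $\det b''$ for even $q$. Hence in the degenerate case one of $b',b''$, say
$S_0$, is singular and orthogonal to both, and $S_0=b''$ if $q$ is even. The
hypotheses give $\langle S,S_0\rangle\ne0$ on the plane. So $\det(S+cS_0)$ takes
all values as $c$ varies.
\end{proof}

Now let $\ov G$ be a simple algebraic group with a Steinberg endomorphism $\sigma$,
and let $g\in G=\ov G_\sigma$. Omitting a bar means passing to $\sigma$-stable
points. Simple roots are numbered as in Bourbaki. The {\em type} of a parabolic
subgroup is the set of simple roots of its Levi factor.

A $\sigma$-stable parabolic subgroup $\ov P$ with unipotent radical $\ov Q$ is
{\em admissible} if it is opposite to $g\ov Pg^{-1}$. Put
$\ov M=\ov P\cap g\ov Pg^{-1}$. Since $Q$ is transitive on the $\sigma$-stable
opposites of $\ov P$, we have $g=xv$, where $v\in Q$ and $x$ interchanges $\ov P$
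and $g\ov Pg^{-1}$. For an involution $t\in xM$ we obtain
\begin{equation}\label{main}
tg=yv,\qquad y=tx\in M.
\end{equation}
A $\sigma$-stable parabolic subgroup of self-opposite type that contains an
admissible one is itself admissible.

\begin{lem}\label{opp}
A $\sigma$-stable parabolic subgroup $\ov R\le\ov P$ is admissible exactly when
$\ov R\cap\ov M$ is opposite in $\ov M$ to its conjugate under $x$. If $\ov P$ is
minimal among the admissible subgroups, then $x$ centralizes the derived subgroup
$\ov M{}'$.
\end{lem}

\begin{proof}
The first claim follows from $g\ov Rg^{-1}=x\ov Rx^{-1}$. A nontrivial automorphism
of a thick spherical building maps some nonempty simplex to an opposite one
\cite[Proposition 4.2]{AB}. Hence for minimal $\ov P$ the element $x$ acts trivially
on the building of $M$, and so on $\ov M{}'$.
\end{proof}

Suppose next that $\ov G$ is adjoint and that its Weyl group contains $-1$. Let
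$\ov M$ be a $\sigma$-stable Levi subgroup, and let $\theta$ invert a maximal torus
of $\ov M$. Then $\theta^2=1$, and $Z(\ov M)$ is a torus inverted by the coset
$\theta\ov M$. So all elements of a coset of $Z(\ov M)$ in $\theta\ov M$ have the
same square. Call an element of $\theta\ov M/Z(\ov M)$ {\em good} if it is conjugate
to the image of $\theta$, or if $p=2$ and its square is trivial. The preimages of a
good element are involutions. If it is $\sigma$-stable, it has $\sigma$-stable
preimages by Lang's theorem.

In \eqref{main} we have $x\in\theta\ov M$. On a split component of type $A$, the
element $x$ acts as the duality of a bilinear form $b$, and the dualities of
symmetric forms are good. So the corresponding component of $y$ can be any of the
matrices $Sb$ of Lemma~\ref{bil}. Moreover, $y$ can be multiplied by any element of
$Z(\ov M)_\sigma$.

\begin{lem}\label{levi}
Let $\ov G$ be as above, and let $\ov L$ be a $\sigma$-stable Levi subgroup. Suppose
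that all components of $\ov L$ have type $A$ or $B$, or that $p=2$ and all of them
are classical. Then each $h\in L$ is strongly real in $G$. If $\ov G$ has type $E_7$
and $\ov L$ has no three mutually orthogonal roots, then $h$ is inverted by an
involution of $O^{p'}(G)$.
\end{lem}

\begin{proof}
It suffices to write the image of $h$ in each factor of $\ov L/Z(\ov L)$ as a
product of two $\sigma$-stable good elements. In type $A$, every matrix is a
product of two symmetric matrices, and every unitary matrix is a product of two
antiunitary involutions \cite[Chapter 4]{MVW}.

Consider $\operatorname{SO}_{2m+1}(q)$ with $q$ odd. On each orthogonally
indecomposable summand choose an involution $s$ inverting $h$. It anticommutes with
$h-h^{-1}$. So, counting traces in $\mathbb Z$, both $s$ and $sh$ have trace $0$ on
a summand of even dimension. On an odd block with eigenvalue $\lambda=\pm1$ we have
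$\tr s=\pm1$ and $\tr sh=\lambda\tr s$. The number of odd blocks with $\lambda=-1$
is even. Hence the signs can be chosen to give $\tr s=\tr sh=\pm1$, as required.

Let $p=2$. The groups $\Sp_{2m}(q)$, $\Omega_{4m}^\pm(q)$ and ${}^3D_4(q)$ are
strongly real \cite[Theorem 3]{VG}. For $\Omega^\pm_{2m}(q)$ with $m$ odd we need
an inverting involution outside $\Omega$. Add to $h$ an irreducible summand of large
dimension congruent to $2$ modulo $4$. The sum is inverted by an involution in
$\Omega$, which has odd rank on the new summand. Its restriction to the original
space is as required.

For the last claim, the preimage of $\ov L$ in the simply connected group has
connected center. Hence $Z(\ov L)_\sigma\not\le O^{p'}(G)$ for odd $q$, and we
multiply the involution by a suitable element of $Z(\ov L)_\sigma$.
\end{proof}

The class of an element of $\ov Q$ has dimension at most $2\dim\ov Q$. If $u$ is a
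unipotent element of $G$, then the centralizer of a $\sigma$-stable maximal torus of
$C_{\ov G}(u)$ is a minimal Levi subgroup $\ov L$ containing $u$. The next lemma is
read from \cite[Tables 22.1.1--22.1.4]{LS}.

\begin{lem}\label{tab}
Let $d$ be the dimension of the class of $u$. If $\ov L$ has an exceptional
component, then $d\ge36$, $110$, $198$ for $\ov G=F_4$, $E_7$, $E_8$ respectively.
If $\ov G=E_6$ and $d\le48$, or if $\ov G=F_4$, $p$ is odd and $d\le30$, then all
components of $\ov L$ have type $A$.
\end{lem}

\section{Proof of the main theorem}

By the classification of finite simple groups and the results quoted in the
Introduction, it remains to consider the linear, unitary, symplectic and
exceptional groups, and the orthogonal groups in characteristic $2$.

\subsection{Elements that need four involutions}

Let $n\ge5$, and let $g$ be a pseudo-reflection of determinant $a$ whose image in
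$\PSL_n^\eps(q)$ is $3$-reflectional. Over $\ov{\F}_q$ there are then an involution
$t$ and a scalar $c$ such that $y=tg$ is similar to $cy^{-1}$. All but at most two
eigenvalues of $y$ are $\pm1$. After a change of sign, $1$ occurs at least twice.

Suppose that $c\ne\pm1$. Then both other eigenvalues equal $c$, and $1$ occurs
exactly twice. So $p$ is odd and $-1$ is an eigenvalue, while $-c$ is not. This is
impossible. Hence $c=\pm1$, and $a^2=(\det y)^2=c^n$. Thus $a^2=1$ for even $n$, and
$a^4=1$ for odd $n$. In cases (1) and (2) some $a\in Z^n$ violates this.

Now let $\eps=-$, let $n$ and $q$ be odd, and let $g=1+\vartheta vv^*$ be a
transvection. Suppose that its image is $3$-reflectional in case (3) or (4). Since
$n$ is odd, projective involutions lift to involutions of $\GU_n(q)$. For $n\ge5$
the equality $c^n=1$ gives $c=1$, and in case (4) the group is $\SU_3(q)$. So
$y=tg$ is strongly real in $\GU_n(q)$ for some involution $t$.

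From $\tr y=\tr y^{-1}$ we get $(tv,v)=0$. Hence the components $v_\pm$ of $v$ in
the eigenspaces of $t$ are isotropic. Then $g$ lies in an abelian $p$-group
normalized by $t$, and $y$ is conjugate to
$t(1+\vartheta v_+v_+^*)(1+\vartheta v_-v_-^*)$. An involution inverting this
element sends $v_+$ to $\pm v_+$ and $v_-$ to $\pm v_-$. It therefore centralizes
the unipotent part, which is nontrivial. This is a contradiction.

Finally, let $q$ be even in case (4), and let $g=J_3(1)$. Suppose that $tg$ is
strongly real, where $t=1+\alpha vv^*$ with $\alpha\in\F_q$ and $v$ isotropic. If
$t\ne1$, then $\tr tg\in\F_q$ gives $((g+g^{-1})v,v)=0$. Since $g+g^{-1}=(g+1)^2$
is hermitian of rank $1$, the vector $v$ spans the fixed line of $g$. In either
case $tg$ has order $4$. But all involutions of a Sylow $2$-subgroup of $\SU_3(q)$
are central in it, so no element of order $4$ is strongly real.

In the rest of the paper we show that all elements of the other groups are
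$3$-reflectional.

\subsection{Orthogonal and symplectic groups}\label{os}

Let $q$ be even and let $g\in\Omega_{2m}^\pm(q)$, $m\ge3$. This includes
$\SL_4^\eps(q)$. Write $g=t_1t_2$ with involutions from the full orthogonal group.
We may assume that $t_1,t_2\notin\Omega$. Let $A$ and $C$ be their fixed spaces.
If there are orthogonal nonsingular vectors $a\in A$ and $c\in C$, with reflections
$r_a$ and $r_c$, then $g=(t_1r_a)(r_ar_c)(r_ct_2)$ is the required product.

Suppose that there are no such vectors. Since $t_1$ has odd rank, the subspace
$A^\perp\le A$ contains a nonsingular vector. Also $A\cap c^\perp$ is totally
singular for each nonsingular $c\in C$. Hence $A=A^\perp$, and the singular vectors
of $A$ form a hyperplane $A_0$ orthogonal to $C$. By symmetry $C=C^\perp$, so $A_0$
is also the set of singular vectors of $C$. Now $t_1$ and $t_2$ induce distinct
reflections on $A_0^\perp/A_0$. Therefore $g=\rho\perp u$, where $\rho$ is a plane
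rotation and $u^2=1$. Choose a new factorization in which $t_1$ is a reflection.
Then $\dim A>m$, so the vectors $a$ and $c$ exist.

Next let $q$ be odd and let $g\in\Sp_{2m}(q)$ be noncentral. By Lemma~\ref{real} it
suffices to find a skew involution $t$ such that $tg$ has no eigenvalue $\pm1$.
By Lemma~\ref{opp}, each admissible subspace lies in an admissible $W$ with
reduction $\pm1$. Take any skew involution for $t'$. If $\dim W\ge2$, then
Lemma~\ref{bil} gives $Sb$ without eigenvalues in $\F_q$. If $\dim W=1$ and $q>3$,
take $Sb\ne\pm1$.

There remains the case $\dim W=1$, $q=3$, $m\ge2$. After changing the signs of $g$
and of the form if necessary, $g$ is trivial on the orthogonal complement of two
orthogonal hyperbolic pairs $e,f$ and $w,w'$, and
$$ge=f,\quad gf=-e+\alpha f+cw,\quad gw=w,\quad gw'=w'+cf,\qquad c\in\{0,1\}.$$
A determinant calculation shows that the plane $\langle e\pm w,f\mp w'\rangle$ is
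admissible when $\alpha-2\mp2c\ne0$. So the case $\dim W\ge2$ applies, unless $g$ is
a transvection. For a transvection with center $\langle v\rangle$ choose $t$ with
$(tv,v)=0$. Then $-(tg)^2$ is unipotent, and we are done.

\subsection{Linear groups}

The group $\SL_4(q)$ has width $3$ by \cite{KN}. A nonscalar $3\times3$ matrix has
at most one linear invariant factor, so Lemma~\ref{glue} settles $n=3$. Here we use
that, for odd $n$, an involution or its negative has determinant $1$.

Let $n\ge5$, and assume that (1) and (2) fail. Write $g\in\SL_n(q)$ as
$\lambda I_a\oplus g_0$, where $g_0$ has no linear invariant factor and $\lambda=1$
if $a=0$.

If $n$ is odd, then $\lambda^n=\iota^n$ for some $\iota\in Z$ with $\iota^4=1$. So
we may assume that $\lambda^4=1$. The matrix $\lambda I_2$ is $3$-reflectional,
since for $\lambda^2=-1$
$$\lambda I_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}
\begin{pmatrix}0&-\lambda\\ \lambda&0\end{pmatrix}
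\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
Split off such summands until $a\le1$, and apply Lemma~\ref{glue}.

Let $n=2k$. Multiply $g$ by $\lambda^{-1}$, so that $\det g=\pm1$. By
Lemma~\ref{glue}, $g$ is $3$-reflectional in $\GL_n(q)$. This suffices if
$-1\in Z^n$. Otherwise $q$ is odd and $\det g=1$. If $g$ has a $3$-reflectional
summand of odd dimension with a $3$-reflectional complement, we correct the
determinants by changing signs on that summand. So we may assume that $a=0$.

{\em Suppose that $q\ge5$.} There is a subspace $W$ with $V=W\oplus gW$. Indeed, in
a companion basis of even length take $e_1,e_3,\dots$. In a pair of companion bases
of odd lengths $d$ and $d'$ take $e_1,e_3,\dots,e_{d-2}$, then
$e_1',e_3',\dots,e'_{d'-2}$, and $e_d+e'_{d'-1}$.

For $S\in\GL(W)$ define a skew involution $t$ by $t(gw)=Sw$. Then $tg$ is block
triangular with diagonal blocks $S$ and $S^{-1}N$, where $N\in\SL_k(q)$ does not
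depend on $S$. By Lemma~\ref{real}, it suffices to make these blocks cyclic with
mutually reciprocal and coprime characteristic polynomials.

Fix $c\in\F_q\setminus\{0,\pm1\}$. If $N$ is scalar, take for $S$ the companion
matrix of $X^k-c$. Otherwise we use the theorem of B\"unger and Nielsen \cite{BN}.
It states that if $k\ge3$, and $\psi,\chi$ are monic polynomials of degrees $k-1$
and $k$ without root $0$, then every nonscalar invertible $k\times k$ matrix is a
product $AB$, where $\psi$ divides the minimal polynomial of $A$ and $B$ is cyclic
with polynomial $\chi$. Let $\psi$ be the minimal polynomial of a primitive element
of $\F_{q^{k-1}}$, and let $\chi$ be reciprocal to $(X-c)\psi$. Since $\det N=1$,
the factor $A$ is cyclic with polynomial $(X-c)\psi$. Put $S=A$.

{\em Suppose that $q=3$.} Each of the $m$ cyclic summands of $g$ given by its
invariant factors has determinant $\pm1$. By Lemma~\ref{glue} and the remark above,
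we may assume that they all have even dimension. Multiply each by a reflection, so
that its polynomial becomes $(X^2+1)^j$ if its determinant is $-1$, and
$(X^2-1)(X^2+1)^j$ otherwise. Let $t$ be the sum of these reflections.

If the second kind does not occur, then $\det t=1$ and Lemma~\ref{real} applies to
$gt$. Otherwise $gt$ has one-dimensional summands. So $gt=s_1s_2$ with involutions
such that $\det s_1=1$ and $\det s_2=\det t=(-1)^m$. For odd $m$ we apply
Lemma~\ref{det} to $t$ and $s_2$. This is possible if $2m\ne n$. If $2m=n$, then all
invariant factors are equal, $gt$ is an involution, and we take a reflection for
$s_2$.

\subsection{Unitary groups}

Let $g\in\SU_n(q)$, and assume that (1)--(4) fail. A {\em block} is an orthogonally
indecomposable summand of $g$. It is cyclic, and its eigenvalues form one orbit of
the map $\lambda\mapsto\lambda^{-q}$. In this subsection a unitary polynomial is
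called {\em irreducible} if its roots are simple and form one orbit.

Call $\lambda\ne\pm1$ {\em tame} if its orbit contains $\lambda^{-1}$. The elements
of $\F_{q^3}\setminus\{0,\pm1\}$ and those of order $q^2+1$ are tame. The Jordan
structure of a unitary matrix is constant along orbits, so tame eigenvalues never
obstruct reality. By Lemma~\ref{real}, a real element is strongly real if its
primary components for $\pm1$ are. We write $(\lambda)$ for a $1\times1$ block, and
$i$ for a square root of $-1$ when $q$ is odd.

\medskip
{\bf Dimension 3.} Here $Z$ contains an element $\omega$ of order $3$, and $q\ge5$.
Let $g$ be cyclic. If all three elements $\omega^jg$ have eigenvalue $-1$, then $q$
is even and $g=\diag(1,\omega,\omega^2)$ is strongly real. Otherwise assume that
$-1$ is not an eigenvalue of $g$. By Lemma~\ref{lev}(2), $g$ reduces to $(-1)$, and
$b\in\F_q^*$ by \eqref{mult}. So we can make $tg$ similar to $\diag(r,r^{-1},-1)$
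with $r\in\F_q\setminus\{0,\pm1\}$.

If $g$ is neither cyclic nor scalar, then $g=(\lambda)\perp g_1$, where $g_1$ is
nonscalar with eigenvalue $\lambda$. Either $g$ is an involution, or we may assume
that $\lambda\ne\pm1$; a transvection is multiplied by $\omega$ for this. By
Lemma~\ref{lev}(3), we can make $tg$ similar to $\diag(-\lambda,1,-\lambda^{-1})$.
The same argument, with Lemma~\ref{glue} for $\eps=+$, shows for every $q$ that
\begin{equation}\label{hom}
\diag(\lambda,\lambda,\lambda^{-2}),\ \ \lambda^3\ne1,\ \text{ is $3$-reflectional in }
\SL_3^\eps(q).
\end{equation}

\medskip
{\bf The case $n\ge4$, $q\ge4$.} Join the $1\times1$ blocks into pairs with distinct
eigenvalues as long as possible. Those left over form $\lambda I_a$. A nonscalar
$2\times2$ summand reduces to the zero space. By Lemma~\ref{lev}(2), a block of
dimension $m\ge3$ reduces to $J_{m-2}(c)$ for any $c\in Z$ that is not its
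eigenvalue. So even blocks reduce to zero, and larger odd blocks reduce to $(c)$
with at least $q$ choices of $c$. Join the latter into pairs with distinct values of
$c$. If one is left and $a>0$, join it with a block $(\lambda)$.

We obtain an admissible $W$ with scalar reduction. For even $n$, changing $a$
accordingly, we have $g=g_0\perp\lambda I_a$, where $a$ is even and $g_0$ acts on
$W\oplus gW$. Put $k=\dim W$.

{\em Claim. If $\det b\in\F_q^*$, then for some hermitian $S$ all eigenvalues of
$Sb$ are tame, apart from those of one cyclic diagonal block with polynomial
$X^l-c$, where $c\in\F_q\setminus\{0,\pm1\}$.}

While the dimension exceeds $2$ and the form is not quasihermitian, split off a
line by Lemma~\ref{herm}(1), and give it an eigenvalue in $\F_q\setminus\{0,\pm1\}$.
If a plane remains whose form is not quasihermitian, apply Lemma~\ref{herm}(2) with
$D=1$ and $\tau=\eta+\eta^{-1}$, where $\eta$ has order $q^2+1$. Otherwise the
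remaining form is $\mu b_0$ with $b_0$ hermitian of dimension $l$, and
$\mu^l\in\F_q$. The companion matrix of $X^l-c\mu^{-l}$ is self-adjoint for some
hermitian form, and all such forms are equivalent. So it can be written as $Sb_0$.
This proves the claim.

The exceptional block is matched on $V/W^\perp$ by a cyclic block with the coprime
polynomial $X^l-c^{-1}$. Suppose that $t'g'$ is real, and that its eigenvalues are
tame or are fourth roots of unity. Then $tg$ is real, and its primary components
for $\pm1$ are those of $t'g'$.

If $q$ is even, we may assume by \ref{os} that $n\ge5$, so $q+1$ divides $n$. Scale
$g$ so that its reduction is $1$. Then $\det b\in\F_q$, and we take $t'=1$.

Let $q$ be odd, so that $n$ is even. Put $\lambda=1$ if $a=0$. If $\lambda^n=1$,
scale $g$ to get $\lambda=1$. By \eqref{mult}, the claim applies to
$\vartheta^{-1}b$. Taking skew involutions for $t_H$ and $t'$, we finish by
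Lemma~\ref{real}.

Let $n=4$ and $\lambda^4\ne1$, so that $g=\lambda I_2\perp g_0$. If $\lambda$ is not
an eigenvalue of $g_0$, then an isotropic complement to the $\lambda$-eigenspace is
admissible, and we argue as for $a=0$. Otherwise Lemma~\ref{lev}(3) gives an
involution $t$ of determinant $1$ with $tg$ similar to
$\diag(\lambda,-\lambda,\lambda^{-1},-\lambda^{-1})$, and Lemma~\ref{real} applies.

There remains the case $\lambda^n=-1$, $a\ge2$. Now $i\in Z$, $q\ge7$, and every
involution of $\GU_n(q)$ represents an element of $\PSU_n(q)$. Scale $g$ so that
$\lambda=1$ and $\det g=-1$. If $k$ is odd, then $\det b\in\F_q$, and we take
$t'=1$. Let $k$ be even.

Suppose first that $g_0$ is a sum of $k$ nonscalar $2\times2$ summands with the same
determinant $\delta$. Then $(-\delta)^k=-1$, so the order of $-\delta$ is divisible
by $4$. Hence $(-\delta)^{2j-1}\ne\pm1$. By Lemma~\ref{lev}(3), the $j$th summand
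can be turned into $\diag((-\delta)^{1-j},(-\delta)^j)$. The sum of these matrices
is real and semisimple.

In all other cases we can choose $W$ so that not all multipliers are equal. Indeed,
in the last reduction from dimension $3$ or $4$, at most five of the $q+1\ge8$
values of $c$ are forbidden or give equal multipliers. Then $b$ is not
quasihermitian.

Pass from $g$ to $ig$, for which $\det b\in\vartheta\F_q$. By Lemma~\ref{herm}(1)
applied to $\vartheta^{-1}b$, we can triangularize $b$ so that its last diagonal
entry lies in $\vartheta\F_q$. Apply the claim to the preceding $k-1$ dimensions.
The reduction is $g_1\perp iI_a$, where $g_1\in\SU_2(q)$ is nonscalar. If
$g_1=\diag(i,-i)$, leave it unchanged. Otherwise, by Lemma~\ref{lev}(1), turn
$g_1\perp(i)$ into $\diag(-i,z,z^{-1})$, where $z\in\F_q\setminus\{0,\pm1\}$ is not
an eigenvalue of $g_1$. Changing signs on the remaining blocks $(i)$ makes $t'g'$
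real and semisimple.

\medskip
{\bf Two reductions for $q\le3$.} Call an element $h$ {\em standard} if, for some
involution $t$, the product $th$ is strongly real or is the sum of a strongly real
element and one block $(x)$.

(P) Suppose that two successive reductions along lines have multipliers $\mu$ and
$\mu^{-1}$, where $\mu\ne\pm1$. The form $b$ on the resulting plane has determinant
in $\F_q$ and is not quasihermitian. By Lemma~\ref{herm}(2), we can give $Sb$ tame
eigenvalues of order $q^2+1$. So $h$ is standard, or $3$-reflectional, whenever its
reduction is. We say that $h$ may be {\em replaced} by the reduction.

(D) A cyclic $h$ of dimension $m\ge5$ and determinant $\delta$ may be replaced by
any cyclic element of dimension $m-4$ and determinant $\delta$. To see this, apply
Lemma~\ref{lev}(2) twice. As the intermediate polynomial take an irreducible one of
degree $m-2$ and determinant $\mu^{\pm1}\delta$ that does not divide the polynomial
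of $h$. Counting elements of the cyclic group of order $q^l-(-1)^l$ shows that
irreducible polynomials of degree $l\ge3$ exist for every determinant, except for
$q=2$, $l=3$ and determinant $1$. For $q=2$ and $m=5$ we use (D) only when $h$ has
no irreducible cubic factor.

\medskip
{\bf The case $q=3$.} Here $n$ is even. By Lemma~\ref{det} if $4\mid n$, and because
$-1\in Z^n$ otherwise, it suffices to show that some $Z$-multiple of $g$ is
standard. Replacing $t$ by $-t$ changes $(i)$ into $(-i)$. So sums of standard
elements are standard.

Every block other than $J_2(\lambda)$ is standard. So is every cyclic sum of
$J_2(\lambda)$ with a block of dimension at least $2$ that is not of this form.
Indeed, let $\delta$ be the determinant. The blocks $J_m(\pm1)$ with odd $m$ lie in
orthogonal groups and are strongly real. In the other cases of dimension $2$, $3$,
$4$, apply Lemma~\ref{lev}(1) with the following polynomials:
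$$\begin{array}{c|l|l}
\text{dimension}&\delta=\pm1&\delta=\pm i\\ \hline
2&\text{does not occur}&(X-1)(X+\delta)\\
3&(X^2+1)(X+\delta)&(X^2-1)(X-\delta)\\
4&\Phi_5\text{ or }\Phi_{10}\text{, if }\delta=-1&(X-1)^3(X+\delta)\text{ or }(X+1)^3(X-\delta)
\end{array}$$
Here $\Phi_j$ is the cyclotomic polynomial. Where two polynomials are given, at
least one is coprime to the original one. In dimension $4$ with $\delta=1$, use (P)
with an irreducible intermediate quadratic. In dimension at least $5$, use (D) and
induction, choosing the new element irreducible or diagonal.

Each $J_2(\lambda)$ can be turned into $J_2(1)$, by a sign or by
Lemma~\ref{lev}(1), and $J_2(1)\perp J_2(1)$ is strongly real. So we may assume that
the number of blocks $J_2(\lambda)$ is odd. It suffices to find a standard summand
containing an odd number of them. Scale $g$ so that one of them is $J=J_2(1)$. Its
line has multiplier $1$.

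We need one more replacement. If a line in another summand also has multiplier $1$,
then the form on the sum of the two lines is $i$ times a hermitian form. We can then
make $tg$ contribute the polynomial $X^4+1$. The standard forms constructed above
have no eigenvalues of order $8$, so the two summands may be replaced by their
reductions. Now consider the other blocks of $g$.

(a) If one has dimension at least $2$, is not a $J_2(\lambda)$ and has no eigenvalue
$1$, then its sum with $J$ is cyclic and standard.

(b) If one is $J_m(1)$ with $m\ge4$, reduce it with multiplier $1$ to $\diag(i,-i)$
or to an irreducible block, and use the replacement just described.

(c) Suppose that there are three blocks $J_2(\lambda)$. After scaling $g$ by $i$ if
necessary, their lines carry the form $b=I_3$ or $b=\diag(i,1,i)$. It suffices to
make the polynomial of $Sb$ an irreducible cubic over $\F_3$, whose roots are tame.
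For $I_3$ use Lemma~\ref{bil}(3). For $\diag(i,1,i)$ take
$$S=\begin{pmatrix}1&1&0\\1&1&z\\0&\bar z&-1\end{pmatrix},\qquad z\bar z=-1,$$
which gives $X^3-X^2+X+1$.

If (a)--(c) do not apply, all the other blocks are $(\mu)$ or $J_3(1)$, and their
number is even. If there is no $J_3(1)$, then there are at least four of them, or
there are two with product $1$. Hence one of the following pairs occurs.

(d) $(i),(-i)$, or $J_3(1),J_3(1)$. By (P) the second pair may be replaced by the
first. The line of $\diag(i,-i)$ has multiplier $1$, so it absorbs $J$.

(e) $J_3(1),(\mu)$ with $\mu\ne1$. Choose $c=\pm i$ with $c\ne\mu$. Reduce $J_3(1)$
to $(c)$ and $J\perp(\mu)$ to $(\mu/c)$, and apply (P).

(f) $(-1),(-1)$. Reduce $J\perp(-1)$ to $(i)$, then $\diag(i,-1)$ to zero, and apply
(P).

(g) $(\mu),(\mu)$ with $\mu=\pm i$. Reduce $J\perp(\mu)$ to $(-\mu)$ along a line
$\langle v\rangle$. Its multiplier is $-1$, so we can give $v$ either eigenvalue
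$r=\pm1$. Turn $\diag(-\mu,\mu)$ into an element with eigenvectors $m_1,m_{-1}$ for
$1,-1$. Then $tg\,m_j=jm_j+r\ell(m_j)v$, where the functional $\ell$ does not depend
on $r$. It is nonzero, because $-\mu$ is not an eigenvalue of $J\perp(\mu)$. Choose
$r$ with $\ell(m_r)\ne0$. Then $tg$ is similar to $J_3(r)\perp(-r)$.

(h) $(1),(1)$, or $J_3(1),(1)$. Let $t$ be an involution whose eigenspaces $U_\pm$
both have dimension $2$, respectively $3$. Take nonzero isotropic $e_\pm\in U_\pm$.
In the second case also take $w_\pm\in U_\pm\cap e_\pm^\perp$ of norm $1$. Let $u$
be a transvection with center $e_+-e_-$, multiplied in the second case by the
Eichler transformation defined by $e_++e_-$ and $w_++w_-$. Then $u$ is similar to
our summand. Conjugating $tu$ by the unipotent radical of the stabilizer of
$\langle e_+,e_-\rangle$, we can discard the terms of $u$ that mix $U_+$ and $U_-$.
So $tu$ is similar to $J_m(1)\perp J_m(-1)$ with $m=2$, respectively $3$. Hence
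$t\cdot iu$ is strongly real by Lemma~\ref{real}, and $ig$ is standard.

\medskip
{\bf The case $q=2$.} By \ref{os}, every element of $\SU_4(2)$ is $3$-reflectional.
So let $3\mid n$ and $n\ge6$, and write $Z=\langle\omega\rangle$. Pair the
$1\times1$ blocks as before, and scale $g$ so that those left over equal $(1)$.
A {\em piece} is a nonscalar $2\times2$ summand or a block of dimension at least
$3$. We may discard $3$-reflectional summands, in particular the blocks $(1)$.

In applying (D) we choose the new element nonscalar in dimension $2$, equal to
$\diag(1,\omega,\omega^2)$ in dimension $3$ with determinant $1$, and irreducible in
all other cases.

{\em Step 1. We remove the blocks $J_3(\lambda)$, creating at most one unpaired
block $(\delta)$ with $\delta\ne1$.} By Lemma~\ref{lev}(1), two of them can be
turned into the strongly real element $J_3(\omega)\perp J_3(\omega^2)$. So let their
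number be odd. If $g$ has a $1\times1$ block, we may assume that it is $(1)$, and
discard $J_3(\lambda)\perp(1)\in\SU_4(2)$. This breaks at most one pair. Otherwise
we are free to scale $g$.

If there are three blocks $J_3$, we may take them to be $J_3(1)$, $J_3(\mu)$,
$J_3(\mu')$, where $\mu=\mu'$ only if $\mu=1$. By (P), replace the last two by
$\diag(\omega,\omega^2)$. By (D), replace the resulting cyclic sum by $(1)$.

Suppose that there is just one block $J_3(\lambda)$, and let $B$ be another block.
If $\lambda$ is not an eigenvalue of $B$, apply (D) to their sum. If
$B=J_m(\lambda)$ with $m\ge4$, scale to $\lambda=1$. Reduce $J_3(1)$ to $(\omega)$,
and reduce $B$ to a piece of determinant $\omega^2$, namely $J_2(\omega)$ or an
irreducible one. If $B=J_2(\lambda)$, scale to $\lambda=\omega$. Reduce
$J_3(\omega)$ to $(\omega^2)$ and $B$ to zero. In both cases (P) applies.

{\em Step 2.} By (D), we may assume that all pieces have dimension at most $5$.
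Pieces of determinant $1$ can be discarded: those of dimension $2$ or $4$ lie in
symplectic groups, and those of dimension $5$ are replaced by $(1)$.

A piece of determinant $\delta\ne1$ admits the following reductions. In dimension
$2$ it reduces to zero. In dimension $3$ it has polynomial $X^3-\delta$ and reduces
to $(1)$ or to $(\delta^2)$. In dimension $4$ it reduces, with either multiplier
$\omega^{\pm1}$, to a $2\times2$ piece. In dimension $5$ it reduces to a piece with
polynomial $X^3-\delta^2$, or to some $J_3(\mu)$. None of these multipliers is $1$.

Using (P) and the first listed reduction of another piece, we remove the pieces of
dimension $4$ one at a time. If no other piece is left, then the remaining summand
is $(\delta^{-1})$, and (D) replaces the cyclic sum by $(1)$.

{\em Step 3.} Each remaining summand, of determinant $\delta\ne1$, can be turned
into a strongly real element plus $(\delta)$. For this use Lemma~\ref{lev}(3) in
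dimension $2$, the polynomial $(X-1)^2(X-\delta)$ in dimension $3$, and (D) in
dimension $5$. So summands with inverse determinants cancel. It remains to consider
three summands with the same determinant $\delta$, at least two of which are pieces.

Suppose that the largest has dimension $3$ or $5$. Reduce it to determinant
$\delta^2$, reduce a second piece to determinant $1$, and apply (P). If a block
$J_3(\mu)$ appears, then both pieces had dimension $5$, and (D) replaces the sum of
their reductions by a $2\times2$ piece. In each case the result cancels the third
summand.

Suppose that all pieces have dimension $2$. If one is $J_2(\delta^2)$, turn it into
$\delta^2I_2$, which cancels the other two summands. Otherwise the sum is
$\delta I_3\perp I_j$ with $j\ge2$, and $\delta I_3\perp(1)\in\SU_4(2)$. This
completes the unitary case.

\subsection{Exceptional groups other than $E_6^\eps(q)$}\label{exc}

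The group ${}^3D_4(q)$ is strongly real \cite{VG}. Let $\ov G$ be adjoint of type
$G_2$ (with $q\ge3$), $F_4$, $E_7$ or $E_8$, and let $1\ne g\in G_0=O^{p'}(G)$.
Note that $G_0=G$, except for type $E_7$ with $q$ odd. Let $J$ be the type of a
minimal admissible parabolic subgroup. By Lemma~\ref{opp}, the Weyl group of $J$
contains $-1$. We apply \eqref{main} to the overgroup of some type $I\supseteq J$.
Unless stated otherwise, $I=J$.

Let $y_s$ be the semisimple part of $y$, and choose a $\sigma$-stable maximal torus
of $\ov M$ containing it. Let $\Psi$ be the set of roots that are trivial on $y_s$.
If $y=y_s$, keep in $\Psi$ only the roots of $\ov Q$. The element $tg$ is conjugate
to one with semisimple part $y_s$. Hence it is conjugate into the $\sigma$-stable
Levi subgroup $\ov L$ whose roots are those in the linear span of $\Psi$. In each
case we arrange that Lemma~\ref{levi} applies to $tg$.

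We use the following observation. Suppose that $I$ has a component $A$ of type
$A_2$ on which $y$ has an irreducible polynomial, and that on the other components
the eigenvalues of $y$ lie in $\F_{q^2}$. Then
\begin{equation}\label{perp}
\Psi\perp A .
\end{equation}
Indeed, $\sigma$ permutes $\Psi$ as an element $w$ of the Weyl group, and $w^2$ is a
rotation of order $3$ of the plane of $A$. Let $\gamma\in\Psi$ be not orthogonal to
$A$. Then either $\gamma\in A$, or $w^2\gamma-\gamma$ is a root of $A$ or twice such
a root. So the ratio of two eigenvalues on $A$ is $\pm1$, which is impossible.

\medskip
{\bf The generic case.} In type $F_4$, suppose that $\{2,3\}\not\subseteq J$. Let $I$
omit only one node, which is $2$ or $3$. By Lemma~\ref{bil}(3) and \eqref{perp}, we
can make $\ov L$ of type $A$.

In types $E_7$ and $E_8$, suppose that $J\not\supseteq\{2,3,4,5\}$. If $4\in J$,
then it is an isolated node of $J$. On the component $\{2,4\}$ of $J\cup\{2\}$ we
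get a duality of a projective plane, which has a nonabsolute point and a
nonabsolute line. So by Lemma~\ref{opp} we may assume that $4\notin J$. Let $I$ omit
only the node $4$, and make $y$ irreducible on $A=\{1,3\}$.

In $E_8$, by Lemma~\ref{bil}, we can give $y$ one irreducible quadratic factor on
the component $A_4$, with all its other eigenvalues outside $A$ in $\F_q$. Let
$\beta$ be the root corresponding to this factor. If $\gamma\in\Psi$ were not
orthogonal to $\beta$, then $\gamma$ or $\gamma-w\gamma$ would be $\pm\beta$, which
is not trivial on $y_s$. Thus $\Psi$ lies in $(A\cup\{\beta\})^\perp$, of type $A_5$.

In $E_7$, the system $A^\perp$ has type $A_5$, which suffices for even $q$. Let $q$
be odd. On the natural module of this $A_5$, the element $y$ has three diagonal
$2\times2$ blocks, coming from the components $A_1$ and $A_3$ of $I$. We have
$t\in G_0$ exactly when the product of their determinants is a square. By
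Lemma~\ref{bil}(2), make the first block irreducible, give the second the polynomial
$X^2-1$, and adjust the determinant by the third. Then one of the first two blocks
has eigenvalues that occur only once. So $\Psi$ lies in a subsystem $A_3$, and
$tg$ is strongly real in $G_0$.

In type $G_2$, suppose that $J=\varnothing$, and let $I$ consist of the long simple
root. By Lemma~\ref{bil}(2), we can make $y\in M\cong\GL_2(q)$ an element with an
eigenvalue $\zeta$ of order $q^2-1$. The positive roots take the values
$\zeta^{\pm j}$ on $y$, where $j=1,q-1,q,q+1,q+2,2q+1$. So $\Psi=\varnothing$.

\medskip
The following types $J$ remain: $|J|=1$ in $G_2$; $B_2,B_3,C_3$ in $F_4$;
$D_4,D_4A_1,D_6$ in $E_7$; and $D_4,D_4A_1,D_6,E_7$ in $E_8$.

\medskip
{\bf Types $D_4$ and $D_4A_1$ in $E_8$.} Let $I=\{2,3,4,5,7,8\}$ and $A=\{7,8\}$.
Choose $t$ trivial on $D_4$ and a polarity on $A$, with $y$ irreducible on $A$. This
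$t$ is an involution. Indeed, modulo $Z(\ov M)$ it is conjugate to a representative
of $-1$ in the subgroup $\operatorname{Spin}_8$ centralizing $D_4$, and such a
representative has order $2$.

By \eqref{perp}, $tg$ is conjugate to $yu$, where $u\in C_Q(y)$ lies in the subgroup
$E_6$ orthogonal to $A$. Since $y$ centralizes $D_4$, the group $C_{\ov G}(y)^0$ is
a Levi subgroup of type $D_4$, $D_5$ or $E_6$. The class of $u$ in $E_6$ has
dimension at most $48$. By Lemma~\ref{tab}, a minimal Levi subgroup of
$C_{\ov G}(y)^0$ containing $u$ has type $A$. It also contains $y$.

\medskip
{\bf The other types for even $q$.} Now $x^2=1$. Taking $t=x$, we get $tg=v\in Q$.
The class of $v$ has dimension at most $102$ in $E_7$, at most $180$ in $E_8$, and
at most $30$ in $F_4$ if $J\ne B_2$. So Lemmas~\ref{tab} and \ref{levi} apply.

In $G_2$, let $y$ generate $Z(\ov M)_\sigma$. Then $C_Q(y)=1$, unless $q=4$ and $J$
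is long. In that case all nontrivial elements of $C_Q(y)$ are $M$-conjugate to root
elements. So $tg$ lies in a Levi subgroup of semisimple rank at most $1$.

In $F_4$ with $J=B_2$, it suffices to make $y_s\ne1$ centralize two orthogonal long
root subgroups. Then its centralizer is not $A_2\tilde A_2$, and so lies in a proper
Levi subgroup. For $q>2$ take $1\ne y\in Z(\ov M)_\sigma$. For $q=2$ take $I=C_3$.
Here $x$ induces a nontrivial element of $\Sp_6(2)$ which, as in \ref{os}, lies in a
natural subgroup $\Sp_4(2)\cong S_6$. Its product with a suitable involution of this
$S_6$ is not a $2$-element, as required.

\medskip
{\bf The other types for odd $q$.} In (a)--(c) we work in the simply connected
group, so that $t$ represents an element of $G_0$.

(a) Let $\ov G=G_2$, or let $J$ be $C_3$, $D_6$, $E_7$ in $F_4$, $E_7$, $E_8$
respectively. Let $\beta$ be the positive root orthogonal to $J$. Then
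$x^2=h_\beta(-1)$. There is $s\in M'$ with $s^2=h_\beta(-1)$. In $G_2$ take a lift
of a reflection. Otherwise take the product of such lifts for three mutually
orthogonal roots that are orthogonal to $\beta$ in a subsystem $D_4$. Put $t=xs$.
Then $y=s^{-1}$, and $y^2$ acts as $-1$ on all root subgroups of $\ov Q$ except
$U_\beta$. So $\Psi=\{\beta\}$.

(b) Let $J$ be $B_2$, $D_4A_1$, $D_6$ in $F_4$, $E_7$, $E_8$ respectively. Consider
the subsystem $B_4$, $D_6$, $D_8$ with coordinates $e_j$, in which the roots
$\beta_{1,2}=e_1\pm e_2$ are orthogonal to $J$. The element
$x^2=h_{\beta_1}(-1)h_{\beta_2}(-1)$ is the image of the element $-1$ of the
corresponding spin group. It acts as $-1$ on all roots of $\ov Q$ outside this
subsystem.

Choose $s\in M'$ in the spin group with $s^2=x^2$, acting on the orthogonal module
as $-1$ on a plane and trivially on its complement. Put $t=xh_{\beta_1}(-1)s$. Then
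$y^2=x^2$, and the $(-1)$-eigenspace of $y$ on the orthogonal module has dimension
$6$. So $\Psi$ lies in the span of $e_1,e_2,e_3$, and $\ov L$ has type $B_3$ or
$A_3$.

(c) Let $J=B_3$ in $F_4$. Then $x\in\operatorname{Spin}_9$ has a $(-1)$-eigenspace
of dimension $8$, so $x^2=1$. Take $t=x$, and apply Lemma~\ref{tab} to $v$.

(d) Let $J=D_4$ in $E_7$, and put $I=J\cup\{7\}$. The form on the component $\{7\}$
is not alternating. So we can give $y$ an eigenvalue of order $q^2-1$ there. In
particular, the determinant of this component is a nonsquare. On $D_4$ let $t$ be
good, acting as an element $s$ that inverts the split torus. Multiplying $s$ by an
element of this torus, we arrange that $t\in G_0$. The element $y$ is semisimple.

The roots of $D_4$ take values $\pm1$ on $y$, while $\alpha_7(y)\ne\pm1$. So if a
root $\gamma$ with $\gamma(y)=1$ were not orthogonal to $\alpha_7$, then its image
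under $\sigma$ would be nontrivial on $y$. Hence $\Psi$ lies in $D_6=\alpha_7^\perp$.

The $56$-dimensional symplectic module has a summand $12\otimes2$ for $D_6A_1$.
Since $y\in G_0$, it acts on the $12$-dimensional factor as a similitude with a
nonsquare multiplier $\nu$. On the $8$-space belonging to $D_4$ its square is $\nu$,
so its eigenvalues there lie outside $\F_q$. The other four eigenvalues lie in
$\F_q$. Thus $\Psi\subseteq\{e_1\pm e_2\}$, and Lemma~\ref{levi} applies.

\medskip
{\bf The Suzuki and Ree groups.} In ${}^2B_2(q)$ and ${}^2G_2(q)$ with $q>3$, every
$g\ne1$ has an admissible Borel subgroup. We take $y$ regular, so that $tg$ is
conjugate to $y$.

In ${}^2F_4(q)$ with $q>2$, choose a maximal parabolic subgroup containing a minimal
admissible one, and let $M_1$ be its Levi factor. As $x^2=1$, we can take for $y$
any nontrivial element of $Z(M_1)$, and then $C_G(y)=M_1$ by \cite{Sh}. If $J$ is
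nonempty, then $tg$ is conjugate to $y$. If $J$ is empty, choose $M_1$ with derived
subgroup $\SL_2(q)$, and apply Lemma~\ref{levi} to $M_1$.

For the Tits group let $t$ lie in the class $2B$ of \cite{At}. The pairs
$(\chi(1),\chi(t))$ with $\chi\ne1$ and $\chi(t)\ne0$ are $(78,-2)$, $(300,-4)$,
$(325,-11)$, $(351,15)$, $(650,10)$, $(675,3)$, and twice each of $(26,2)$,
$(27,3)$, $(351,-9)$, $(624,16)$, $(702,6)$, $(1300,-12)$. Hence
$\sum_{\chi\ne1}\chi(t)^6/\chi(1)^4<1/200$. If $|g|>2$, then $|C_G(g)|\le192$. By
the Cauchy--Schwarz inequality,
$\sum_\chi\chi(t)^3\chi(g^{-1})/\chi(1)^2\ne0$. So $g$ is a product of three
conjugates of $t$.

\subsection{The groups $E_6^\eps(q)$}

Let $\ov G$ be simply connected of type $E_6$, and let $g\in G$ be noncentral. We
may multiply $g$ by elements of $Z(G)$. Let $F=F_4(q)$ be the subgroup of $G$
centralized by the graph automorphism. Let $\theta\in F$ be an involution
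representing the longest element of the Weyl group.

By Lemma~\ref{opp}, the type $J$ of a minimal admissible subgroup is $\varnothing$,
$\{2\}$, $\{4\}$, $\{3,4,5\}$ or $\{1,3,4,5,6\}$. If $J=\{4\}$, then the duality on
$\{2,4\}$ gives an admissible subgroup of type $\{2\}$. So either some subgroup of
the type omitting only the node $4$ is admissible, or every minimal admissible
subgroup has one of the last two types.

\medskip
{\bf The first alternative.} Let $\K=\F_q\times\F_q$ for $\eps=+$, and
$\K=\F_{q^2}$ for $\eps=-$. The Levi factor is $M=\SL_3(\K)(F\cap M)$, and $\theta$
acts on $\SL_3(\K)$ as the conjugate inverse transpose. So $x$ acts as the duality
of a sesquilinear form $b$ with $\det b\in\F_q^*$. The center of $G$ consists of the
scalars of norm $1$ in $\SL_3(\K)$. Hence if $b$ is quasihermitian, we may assume
that it is hermitian.

We claim that $b$ is congruent to a block triangular matrix with diagonal blocks
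$d\in\F_q^*$ and $b_0$, such that $Sb_0$ has an irreducible polynomial over $\F_q$
for some hermitian $S$. For hermitian $b$ this follows from Lemma~\ref{bil}(2).
For $\K$ a field, the first block is provided by Lemma~\ref{herm}(1).

Let $\K=\F_q\times\F_q$, and let $N\in\SL_3(q)$ be the first component of
$b^{-1}b^*$. It is nonscalar. A choice of the first block is a choice of a vector
$e$ and a covector $f$ with $f(e)=f(Ne)\ne0$. Let $N_0\in\SL_2(q)$ be the analogue
of $N$ for $b_0$. Then $N_0^{-1}$ is the compression of $N^{-1}$ to $\ker f$ along
$e$. If $N$ is cyclic, take a cyclic $e$ and choose $f(N^{-1}e)$ so that
$\tr N_0\ne2$. If $N$ is a transvection, take $e$ in its center, so that $N_0=1$.
Otherwise $N$ has a $2$-dimensional eigenspace for some $\lambda\ne1$, and $N_0$ has
eigenvalue $\lambda$. In all cases $b_0-b_0^*$ is zero or invertible.

Now $\det b_0\in\F_q^*$. If $b_0$ is hermitian, use Lemma~\ref{bil}(2). If $q$ is
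odd and $b_0$ is $\vartheta$ times a hermitian matrix, we can obtain any $X^2-D$.
In the other cases with $b_0-b_0^*$ invertible, use Lemma~\ref{herm}(2). Finally,
suppose that $\K$ is a field and $b_0-b_0^*$ has rank $1$. Then $b_0$ has the
exceptional shape of Lemma~\ref{herm}(1), and an antidiagonal $S$ gives any pair of
eigenvalues $z,\bar z$. The claim follows.

By the claim, there is an admissible subgroup of type $I=\{1,2,4,6\}$ for which
$x\in\theta\,\SL_2(\K)(F\cap M)$ and $x$ acts on $\SL_2(\K)$ through $b_0$. Here
$F\cap M$ is a Levi subgroup of $F$ of type $A_2\tilde A_1$. The
$\SL_2(\K)$-conjugates of the involutions in $\theta(F\cap M)$ realize every
hermitian $S$ on $\SL_2(\K)$, together with every symmetric matrix on $A_2$. So we
can make $y$ conjugate to an element of $F\cap M$ that is irreducible on both
components.

As in \ref{exc}, a root of $F_4$ trivial on this element is orthogonal to both
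components, and there is no such root. Every root of $E_6$ restricts to a root of
$F_4$, so $y$ is regular in $\ov G$. Hence $tg$ is conjugate to a semisimple element
of $F$, which is strongly real by Lemma~\ref{levi}.

\medskip
{\bf The second alternative.} Take an admissible subgroup of type $\{1,3,4,5,6\}$,
with $Z(\ov Q)=U_\beta$. Write $x=x_1\varphi$, where $x_1$ lies in
$\ov X_1=\langle U_{\pm\beta}\rangle$ and $\varphi\in\SL_6$.

Suppose first that $\varphi$ is scalar. Modulo $Z(G)$ we may assume that
$x\in X_1\le F$. For odd $q$, the construction (a) of \ref{exc} with $s\in F$ makes
$tg$ conjugate to an element of $F$ lying in a Levi subgroup of type $A_1$. For even
$q$ take $t=x$, so that $tg=v$ and $v^2\in U_\beta$. If $v^2\ne1$, then some root
subgroup of $Q$ does not commute with $v$. It is elementary abelian, and its
commutators with $v$ fill $U_\beta$. So one of its elements inverts $v$.

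Now let $\varphi$ be nonscalar, so that $J=\{3,4,5\}$. Below, for $\eps=+$, an
isotropic subspace means a flag of self-opposite type. Since $\varphi$ has a scalar
reduction along a line, $\rk(\varphi-\lambda)\le3$ for some $\lambda$. If this rank
were $2$ or $3$, an isotropic complement to the eigenspace would be admissible, and
Lemma~\ref{opp} would lead to the first alternative. Hence
\begin{equation}\label{ps}
\varphi\text{ is a scalar multiple of a pseudo-reflection.}
\end{equation}

Each admissible line $e$ for $\varphi$ gives a minimal admissible subgroup of type
$\{3,4,5\}$. Let $U_e\le\SL_6$ be the root subgroup of $e$, and pass to the
overgroup of type $\{2,3,4,5\}$. On its $8$-dimensional orthogonal module we get the
product of a reflection and a Siegel transformation. The latter is defined by the
component of $v$ in the six root subgroups of $\ov Q$ that do not commute with $U_e$
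modulo $U_\beta$. If this component is nontrivial, then the fixed space of the
product has codimension $3$. A totally singular complement to it is admissible,
which again leads to the first alternative. So $U_e$ centralizes $v$ modulo
$U_\beta$.

The subgroups $U_e$ generate $\SL_6^\eps(q)$. For $\eps=+$, they generate all
transvections with centers in a spanning set. For $\eps=-$, a nonadmissible
isotropic line lies in a hyperbolic plane whose other $q$ isotropic lines are
admissible. Since $\SL_6^\eps(q)$ has no nontrivial fixed points on $Q/U_\beta$, we
conclude that $v\in U_\beta$.

Thus $g\in\ov X_1\varphi$. By \eqref{ps}, $g$ centralizes a natural subgroup
$\SL_4$ of $\SL_6$. Its centralizer is $\ov X_1\ov X_2T_1$, where $\ov X_2$ is a
second root subgroup $\SL_2$ and $T_1$ is a torus. The centralizer of a natural
$\sigma$-stable $\SL_3\le\SL_4$ is a direct product $\SL_3\times\SL_3$, whose factors
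contain $\ov X_1$ and $\ov X_2$. So
$g=(g_1,g_2)\in\SL_3^\eps(q)\times\SL_3^\eps(q)$, and $g_2$ is a scalar multiple of a
pseudo-reflection. The component of $g$ in $\ov X_2$ is noncentral. So we may
interchange the roles of $\ov X_1$ and $\ov X_2$ in \eqref{ps}, and the same holds
for $g_1$.

If $g_1$ or $g_2$ is a multiple of a transvection, then
$g\in\ov X_1\ov X_2Z(\ov G)$. In this case $g$ is conjugate into $F\,Z(G)$, and
\ref{exc} applies. Otherwise both $g_1$ and $g_2$ are $3$-reflectional by
\eqref{hom}, and hence so is $g$.

This completes the proof of Theorem 1. Theorem 2 follows from it and from
\cite{VG,M}.

\end{document}
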